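\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\WP}{\mathrm{WP}}

\begin{document}

\begin{center}
{\Large\bf Delaunay triangulations, negative curvature\\[4pt] and topological gravity}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\noindent{\bf Abstract:}
We study random Delaunay triangulations of a closed surface of any genus $g$, made of Euclidean triangles and weighted by a local, flip invariant Regge measure. The cone angles are prescribed at $m$ marked vertices, and the curvature is negative at the $n$ other vertices. We show that:
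(1) in the conformal gauge, the measure is exactly a K\"ahler volume form, with the logarithm of the area as prepotential, divided by the determinant of the Faddeev--Popov antighost zero modes;
(2) as $n\to\infty$ the random metric has a continuum limit, which is hyperbolic;
(3) the law of its conformal structure converges in total variation to the Weil--Petersson measure on $\cM_{g,m}$;
(4) the partition function is asymptotic to an explicit multiple of the Weil--Petersson volume, and determines the Witten--Kontsevich intersection numbers.
Topological gravity is thus a continuum limit of random triangulations, at the level of the surfaces themselves.

\tableofcontents

\section{Introduction}

Two-dimensional quantum gravity has two continuum formulations. Polyakov \cite{Polyakov} integrates over metrics in the conformal gauge, and the Faddeev--Popov determinant leads him to Liouville theory. In Witten's topological gravity \cite{Witten}, solved by Kontsevich \cite{Kontsevich}, the amplitudes are intersection numbers on the moduli spaces $\cM_{g,m}$. Mirzakhani \cite{Mirzakhani} showed that these numbers are coefficients of Weil--Petersson volumes. Topological gravity is therefore also a theory of random surfaces, namely hyperbolic surfaces sampled from the Weil--Petersson measure. In this form it is known as Jackiw--Teitelboim gravity \cite{SSS}.

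One would like to derive both formulations from a sum over triangulations. For Liouville theory this has now been done for several families of random maps \cite{HS,HY,OpenAI}. For topological gravity, the link with discrete models has been made through partition functions and matrix integrals. To our knowledge, no model of random triangulations has been shown to converge to Weil--Petersson random surfaces.

David and Eynard \cite{DE} proposed Delaunay triangulations with continuous geometric data as a common ground for the two formulations. On the sphere, they wrote the flat measure on circle intersection angles as a K\"ahler volume form, as a discrete Faddeev--Popov determinant, and in terms of Chern classes. They pointed out the extension to cone points and to higher genus, and asked for the continuum limit. Their measure was later identified with the Weil--Petersson measure of a sphere having one cusp per vertex \cite{CDE}, and these cusped spheres converge to the Brownian sphere \cite{BC}. In that model the Weil--Petersson measure describes the discretization, and lives on a space whose dimension grows with the number of vertices.

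In this article we obtain the Weil--Petersson measure of a \emph{fixed} moduli space as a continuum limit, after the triangulation has been summed over. We use Delaunay triangulations with cone points, and a local measure on the edge lengths of the kind used in Regge calculus \cite{Regge,Hamber}. We only ask that the curvature be negative, and not too large, at the unmarked vertices. No hyperbolic geometry enters the definition. We prove that the triangulated surface converges to a hyperbolic surface with the Weil--Petersson law, in every genus, and we compute the asymptotics of the partition function. Our measure is not the angle measure of \cite{DE}, and we make no claim about the conjectured convergence of that measure to Liouville theory.

The closest earlier work is due to Sauvaget \cite{Sauvaget}. Using intersection theory, he recovered Mirzakhani's volumes as limits of Masur--Veech volumes of $k$-differentials with many zeros, as $k\to\infty$. The idea that many small cone points should imitate a hyperbolic metric comes from there, and Theorem~\ref{thZ} is the counterpart of his result for our ensemble. Our main result, the convergence of the measures and of the metrics, is of a different nature, and its proof does not use his. The Hermitian area form on spaces of flat surfaces and its volume are due to Thurston \cite{Thurston} and Veech \cite{Veech}. On a fixed complex manifold, Berman \cite{Berman} obtained K\"ahler--Einstein metrics from other point processes by a mean field argument, and we use an argument of this kind.

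The proof rests on three facts. At fixed conformal structure, the total mass of the K\"ahler volume form is a Chern number, so it is known exactly. Hadamard's inequality bounds its density sharply enough to force constant curvature. Finally, the remaining determinant is dominated by the Teichm\"uller volume, so no mass escapes to the boundary of moduli space.

\section{Presentation of the results}

\subsection{Euclidean triangulations and the Regge measure}

Fix $g\ge0$, $m\ge0$ and angles $\theta_1,\dots,\theta_m\in(0,2\pi)$. Put $\alpha_a=1-\theta_a/2\pi$, and assume that
\begin{equation}
\chi=2g-2+\sum_{a=1}^m\alpha_a>0 .
\end{equation}
This is the condition for a hyperbolic surface with these cone angles to exist. It allows the sphere, with $m\ge3$.

Let $S$ be a closed oriented surface of genus $g$, with a set $V$ of labelled vertices $p_1,\dots,p_m,z_1,\dots,z_n$, where $n>2\chi$. A triangulation $T$ with vertex set $V$ has $2d$ faces and $3d$ edges, with
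\[
d=m+n+2g-2 .
\]
Loops and multiple edges are allowed. Edge lengths $\ell_e$ satisfying the strict triangle inequalities make $S$ a flat surface with cone points. We write $A_f$ for the area of the face $f$, and $\Theta_v$ for the cone angle at $v$. The triangulation is Delaunay if the two angles opposite to each edge add up to at most $\pi$. Every flat cone surface has a Delaunay triangulation \cite{MS}.

\begin{definition}
The Regge measure on the edge lengths of $T$ is
\begin{equation}\label{RT}
dR_T=\prod_e d(\ell_e^2)\ \prod_f\frac1{8A_f}.
\end{equation}
Write $\Theta_{z_i}=2\pi(1+\beta_i)$. Our ensemble is
\begin{equation}\label{R}
dR=\delta\Big(\sum_fA_f-1\Big)\ \prod_{a=1}^m\delta(\Theta_{p_a}-\theta_a)\ \prod_{i=1}^n\mathbf 1_{\{2\pi<\Theta_{z_i}<3\pi\}}\ dR_T .
\end{equation}
Each labelled flat surface is counted once, and $T$ is a Delaunay triangulation of it. The partition function $Z_n$ is the total mass of $R$.
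\end{definition}

Theorem~\ref{thGauge} will show that this measure does not depend on the triangulation used to describe a surface. In particular it is invariant under flips, and ties between Delaunay triangulations do not matter.

By the Gauss--Bonnet formula, $\beta$ lies in
\[
\Delta_n=\Big\{\beta:\ 0<\beta_i<\tfrac12,\ \ \sum_i\beta_i=\chi\Big\}.
\]
We write $R=\int R_\beta\,d\beta_1\cdots d\beta_{n-1}$, so that $R_\beta$ is the ensemble with all cone angles fixed. For $K>0$, let $\Delta_n(K)$ be the subset of $\Delta_n$ where $\sum_i\beta_i^2\le K/n$.

\subsection{The measure as the volume form of the area}

Draw each face in its own copy of $\mathbb C$. Its three sides, oriented counterclockwise, are then numbers $u_1,u_2,u_3$ with zero sum. For each edge $e$, order its two sides $s,s'$ and choose a rotation $r_e\in U(1)$. Let $\mathcal Z_r$ be the vector space of the families $u$ such that
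\begin{equation}\label{closing}
u_1+u_2+u_3=0\ \text{ on each face},\qquad u_s+r_eu_{s'}=0\ \text{ on each edge}.
\end{equation}
It carries the Hermitian form
\[
\cA(u)=\sum_f\tfrac12\,\mathrm{Im}(\bar u_1u_2).
\]
On the open set $\mathcal Z_r^{\rm pos}$ where all the terms are positive, $u$ defines a flat surface of area $\cA(u)$. The holonomy $t_v$ of $r$ around a vertex $v$ is then $e^{\pm\ii\Theta_v}$. When $\cA$ is non-degenerate, $\vol_\cA$ denotes the Lebesgue measure in coordinates where $\cA$ is diagonal with entries $\pm1$.

\begin{theorem}\label{thArea}
If all $t_v\ne1$, then $\mathcal Z_r$ has dimension $d$ and $\cA$ is non-degenerate on it. For every measurable function $\Phi\ge0$ of the edge lengths,
\begin{equation}\label{eqArea}
\int\Phi\,dR_T=(2\pi)^d\int\frac{dr}{\prod_v|1-t_v|}\int_{\mathcal Z_r^{\rm pos}}\Phi\ d\vol_\cA ,
\end{equation}
where $dr$ is the Haar probability measure on $U(1)^{3d}$.
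\end{theorem}

The proof is given in Sec.~\ref{pfArea}.

\subsection{The conformal gauge: K\"ahler form and Faddeev--Popov determinant}

Let $(X,p)\in\cM_{g,m}$ be a Riemann surface with $m$ marked points. Integrals over $\cM_{g,m}$ are taken in the orbifold sense. Choose a smooth conformal metric $\sigma_0$ of area $1$ on $X$, with area measure $dA_0$ and distance $d_0$. Let $G$ be its symmetric Green function,
\[
\Delta G(\cdot,y)=2\pi(\delta_y-dA_0),\qquad G(x,y)=\log d_0(x,y)+O(1).
\]
Choose $w$ such that the metric $w\sigma_0$ has cone angle $\theta_a$ at $p_a$, and curvature measure $-2\pi\chi\,dA_0$ elsewhere. Near $p_a$, the function $w$ is comparable to $d_0(\cdot,p_a)^{-2\alpha_a}$.

For a probability measure $\nu$ on $X$, define
\begin{equation}\label{phi}
\varphi_\nu=2\chi\int G(\cdot,y)\,d\nu(y),\qquad I(\nu)=\int e^{\varphi_\nu}w\,dA_0,\qquad
\sigma_\nu=\frac{e^{\varphi_\nu}w}{I(\nu)}\,\sigma_0 ,
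\end{equation}
and let $\mu_\nu$ be the area measure of $\sigma_\nu$. This metric has area $1$. Apart from the cone points $p_a$, its curvature measure is $-2\pi\chi\,\nu$.

For $z\in X^n$ we take
\[
\nu_z=\frac1\chi\sum_i\beta_i\delta_{z_i},
\]
and write $\varphi_z$, $I(z)$, $\sigma_z$, $\mu_z$ for the corresponding objects. Then $\sigma_z$ is the flat metric of area $1$ with the prescribed cone angles. In this way $(X,p,z)\in\cM_{g,m+n}$ is a smooth parametrization of the surfaces in the ensemble $R_\beta$ \cite{Troyanov86,Veech}. The Liouville field is $\varphi_z$.

Let $\xi_1,\dots,\xi_g$ be holomorphic 1-forms on $X$ with $\frac\ii2\int\xi_k\wedge\bar\xi_l=\delta_{kl}$. We identify a Hermitian form $\sum H_{ij}v_i\bar v_j$ with the 2-form $\frac\ii2\sum H_{ij}\,dz_i\wedge d\bar z_j$.

\begin{definition}
Suppose that the $z_i$ and the $p_a$ are distinct. For a tangent vector $v=(v_i)$ to $X^n$ at $z$, put $F_v(x)=2\sum_i\beta_i\,v_i\,\partial_{z_i}G(x,z_i)$, and
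\begin{equation}\label{forms}
\Omega(v)=\int|F_v|^2d\mu_z-\Big|\int F_v\,d\mu_z\Big|^2,\qquad
\Lambda(v)=\sum_{k=1}^g\Big|\sum_i\beta_i\,\xi_k(v_i)\Big|^2 .
\end{equation}
\end{definition}

Both forms are non-negative. The integrals converge because the density of $\mu_z$ vanishes like $|x-z_i|^{2\beta_i}$ at $z_i$.

The cotangent space of $\cM_{g,m}$ consists of the holomorphic quadratic differentials $q$ with at most simple poles at the $p_a$. These are the zero modes of the Faddeev--Popov antighost. Its dimension is $D=3g-3+m$.

\begin{definition}
For a conformal metric $\sigma$ on $X$, put $B_\sigma(q)=\int_X|q|^2/\sigma$. In local holomorphic coordinates $(y_k)$ on $\cM_{g,m}$, put
\begin{equation}
\vol_\sigma=\frac{\prod_{k=1}^Dd^2y_k}{\det B_\sigma(dy_k,dy_l)} .
\end{equation}
This is the volume element of the Hermitian form dual to $B_\sigma$.
\end{definition}

Let $e_g(\beta)$ be the elementary symmetric polynomial of degree $g$, with $e_0=1$.

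\begin{theorem}[The measure in the conformal gauge]\label{thGauge}
Let $\beta\in\Delta_n$. The form $\Omega$ has the prepotential $\log I$:
\begin{equation}\label{prepot}
\Omega=\tfrac\ii2\,\partial\bar\partial\log I(z)+\pi\sum_i\beta_i\,dA_0(z_i).
\end{equation}
The top form
\begin{equation}\label{P}
dP_{X,\beta}=\frac1{\pi^{n-g}\,g!\,e_g(\beta)\prod_i\beta_i}\ \frac{\Lambda^g}{g!}\wedge\frac{\Omega^{n-g}}{(n-g)!}
\end{equation}
is a probability measure on $X^n$, and
\begin{equation}\label{gauge}
dR_\beta=C(\beta)\ dP_{X,\beta}(z)\ d\vol_{\sigma_z}(X,p),
\end{equation}
where
\begin{equation}\label{Cbeta}
C(\beta)=\frac{\pi^n(4\pi)^{g-1}\,g!\,e_g(\beta)}{\prod_a2\sin(\theta_a/2)}\ \prod_{i=1}^n\frac{\pi\beta_i}{\sin\pi\beta_i}.
\end{equation}
\end{theorem}

The proof is given in Sec.~\ref{pfGauge}. On the sphere, $P_{X,\beta}$ is the normalized volume form of $\Omega$. In higher genus, $\Lambda^g$ accounts for the holonomy of the flat metric around the handles.

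\subsection{The continuum limit}

On each $(X,p)$ there is a unique conformal metric $h$ of curvature $-1$ with cone angles $\theta_a$ \cite{Troyanov91}. Its area is $2\pi\chi$. Let $\sigma_*=h/(2\pi\chi)$, with distance $d_*$ and area measure $\nu_*$. By \eqref{phi}, $\nu_*$ is the only probability measure such that
\begin{equation}\label{fixed}
\nu=\mu_\nu .
\end{equation}
The Weil--Petersson metric is dual to $B_h$ \cite{ST}. We use Mirzakhani's normalization of its volume form:
\begin{equation}\label{WP}
d\WP=2^D\,\vol_h=(4\pi\chi)^D\,\vol_{\sigma_*},\qquad V_{g,m}(\theta)=\int_{\cM_{g,m}}d\WP .
\end{equation}

Our main result is the following.

\begin{theorem}[Continuum limit]\label{thMain}
The measure $R$ is finite. Sample a triangulated surface from $R/Z_n$. Let $(X_n,p)$ be its conformal structure, $d_n$ its distance, and $d_*,\nu_*$ the hyperbolic data of $(X_n,p)$. As $n\to\infty$:
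\begin{enumerate}
\item The law of $(X_n,p)$ converges in total variation to $\WP/V_{g,m}(\theta)$.
\item In probability, $\sup_{x,y}|d_n(x,y)-d_*(x,y)|\to0$, and the largest circumradius of a Delaunay triangle tends to $0$.
\item In probability, the area measure approaches $\nu_*$ in total variation. The normalized curvature $\nu_z$ and the empirical measure $\nu'_z=\frac1n\sum_i\delta_{z_i}$ approach $\nu_*$ weakly.
\end{enumerate}
The same statements hold for the normalized measures $R_\beta$, uniformly in $\beta\in\Delta_n(K)$ for every fixed $K$.
\end{theorem}

In particular, the triangulated surface converges in law, for the Gromov--Hausdorff--Prokhorov topology, to a Weil--Petersson random hyperbolic surface rescaled to area $1$. The last assertion is a universality statement: the limit does not depend on how the curvature is shared among the vertices. It covers the case of equal cone angles $\beta_i=\chi/n$. The proof is given in Secs.~\ref{pfConc}--\ref{pfMain}.

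\section{Link with topological gravity}

\subsection{The partition function}

\begin{theorem}\label{thZ}
As $n\to\infty$,
\begin{equation}\label{Zn}
Z_n\ \sim\ \frac{(\pi\chi)^n}{(n-1)!}\ (4\pi\chi)^{2-2g-m}\ \frac{V_{g,m}(\theta)}{\prod_{a=1}^m2\sin(\theta_a/2)} .
\end{equation}
\end{theorem}

The proof is given in Sec.~\ref{pfMain}. The first factor is the entropy of the discretization. The second is a power of the Euler characteristic of the punctured surface, that is, a renormalization of the string coupling.

\subsection{Partition function and Chern classes}

Let $\psi_a$ be the Chern class of the cotangent line at $p_a$, and let $\kappa_1$ be the first Mumford class. When all $\theta_a<\pi$, the volume is Mirzakhani's polynomial at imaginary boundary lengths \cite{Mirzakhani,DN,AN}:
\[
V_{g,m}(\theta)=\int_{\overline{\cM}_{g,m}}\exp\Big(2\pi^2\kappa_1-\tfrac12\sum_a\theta_a^2\psi_a\Big).
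\]
This formula is used only in the next statement.

\begin{corollary}
If all $\theta_a<\pi$ and $\chi>0$, then
\begin{multline*}
\int_{\overline{\cM}_{g,m}}\exp\Big(2\pi^2\kappa_1-\tfrac12\sum_a\theta_a^2\psi_a\Big)\\
=(4\pi\chi)^{2g-2+m}\prod_a2\sin(\theta_a/2)\ \lim_{n\to\infty}\frac{(n-1)!\,Z_n}{(\pi\chi)^n}.
\end{multline*}
\end{corollary}

If $2g-2+m>0$, the hypotheses hold for all small angles, so the limit determines the whole polynomial. Its part of top degree generates the Witten--Kontsevich numbers $\int\psi_1^{k_1}\cdots\psi_m^{k_m}$.

\section{Proofs of the results}

\subsection{Proof of theorem \ref{thArea}}\label{pfArea}

Use $(u_1,u_2)$ as coordinates on each face, and define on $\mathcal Z_r$ the measure
\[
d\lambda_r=\prod_fd^2u_1\,d^2u_2\ \prod_e\delta^2(u_s+r_eu_{s'}).
\]

\begin{lemma}\label{lemDet}
If all $t_v\ne1$, then $\dim\mathcal Z_r=d$, the form $\cA$ is non-degenerate on $\mathcal Z_r$, and
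\[
\vol_\cA=2^{-d}\prod_v|1-t_v|\ \lambda_r .
\]
\end{lemma}

\begin{proof}
Let $\mathbb C^{6d}$ have one coordinate per side. Let $\tau$ be the cyclic shift $(\tau u)_k=u_{k+1}$ within each face. Let $J$ be the unitary involution
\[
(Ju)_s=r_eu_{s'},\qquad (Ju)_{s'}=\bar r_eu_s,
\]
and let $\Pi_\pm$ be the projections on its eigenspaces. The operator $\tau J$ permutes the sides in cycles, one around each vertex, and the product of the phases along a cycle is $t_v^{\pm1}$. Hence
\[
|\det(J-\tau)|=\prod_v|1-t_v| .
\]
Put $E=\tau^{-1}-\tau$. Since $\tau^3=1$, we have $(1+\tau)E=1-\tau$, and so
\[
J-\tau=(1-\tau)\Pi_+-(1+\tau)\Pi_-=(1+\tau)(E\,\Pi_+-\Pi_-).
\]
The last factor is block triangular, and $\det(1+\tau)=2^{2d}$. On the range of $\Pi_+$ we therefore get
\begin{equation}\label{detE}
|\det(\Pi_+E\,\Pi_+)|=2^{-2d}\prod_v|1-t_v| .
\end{equation}

Let $H$ be the matrix of $\cA$ in the $4d$ coordinates $(u_1,u_2)$. Its $2\times2$ blocks have zero diagonal and off-diagonal entries $\mp\ii/4$, so $|\det H|=16^{-2d}$. Let $\iota:\mathbb C^{4d}\to\mathbb C^{6d}$ insert the coordinates $u_3=-u_1-u_2$. A computation in one face gives $\iota H^{-1}\iota^*=4\ii E$.

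Let $c:\mathbb C^{4d}\to\mathbb C^{3d}$ be the constraint map $c(u)_e=u_s+r_eu_{s'}$. It equals $\sqrt2\,\Pi_+\iota$, followed by a unitary map. Thus $cH^{-1}c^*$ is unitarily equivalent to $8\ii\,\Pi_+E\,\Pi_+$, which is invertible by \eqref{detE}. In particular $c$ is onto, and its kernel $\mathcal Z_r$ has dimension $d$.

The density of $\vol_\cA$ with respect to $\lambda_r$ is the absolute value of the bordered determinant, as one sees in coordinates where $c$ is a coordinate projection. It equals
\[
\left|\det\begin{pmatrix}H&c^*\\c&0\end{pmatrix}\right|
=|\det H|\,|\det(cH^{-1}c^*)|
=16^{-2d}\,8^{3d}\,2^{-2d}\prod_v|1-t_v| .
\]
This is non-zero, and it is the announced value.
\end{proof}

We now integrate $\lambda_r$ over $r$. For a positively oriented triangle with $u_1=\ell_1e^{\ii\phi}$, the law of cosines gives
\[
d^2u_1\,d^2u_2=\frac{d(\ell_1^2)\,d(\ell_2^2)\,d(\ell_3^2)\,d\phi}{16A_f}.
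\]
The integral over $\phi$ leaves the weight $\pi/(8A_f)$. For an edge,
\[
\int dr_e\ \delta^2(u_s+r_eu_{s'})=\frac1\pi\,\delta(|u_s|^2-|u_{s'}|^2).
\]
With $2d$ faces and $3d$ edges, this gives
\[
\int dr\int_{\mathcal Z_r^{\rm pos}}\Phi\,d\lambda_r=\pi^{-d}\int\Phi\,dR_T .
\]
Together with Lemma~\ref{lemDet}, this is \eqref{eqArea}. \hfill$\square$

\subsection{Proof of theorem \ref{thGauge}}\label{pfGauge}

\subsubsection{Holonomy, scale and phase}

Rotating the faces acts on $r$ and preserves $\cA$. The inner integral in \eqref{eqArea} therefore depends only on the character of $\pi_1(S\setminus V)$ defined by $r$, and this character is Haar distributed. Its Haar measure is the product of two factors. The first is $\prod d\Theta_v/2\pi$, over all vertices but $z_n$. The second is the Haar probability measure $d\rho$ on the characters $\rho$ with given $t_v$, which form a translate of $\mathrm{Hom}(\pi_1S,U(1))$.

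At a point $u$ with $\cA(u)=1$, split $\mathcal Z_r=\mathbb Cu\oplus u^\perp$. The line $\mathbb Cu$ changes only the area and the global phase, and its Lebesgue measure is $\frac12\,d\cA\,d\phi$. After fixing the area and integrating over the phase, it contributes a factor $\pi$. Each $\delta(\Theta_{p_a}-\theta_a)$ contributes $1/2\pi$. Hence
\begin{equation}\label{step1}
dR_\beta=\frac{\pi\,(2\pi)^{n+2g-2}}{\prod_a2\sin(\theta_a/2)\ \prod_i2\sin\pi\beta_i}\ \ d\rho\ \ d\vol_{\cA|u^\perp},
\end{equation}
where $u^\perp$ is the tangent space to the surfaces of area $1$ with fixed holonomy.

\subsubsection{Splitting of the area form}

Let $\omega=d\zeta$, where $\zeta$ is the flat coordinate on each face. It is a holomorphic 1-form with values in the flat unitary line bundle defined by $r$, and $|\omega|^2=\sigma_z$. In a conformal coordinate $x$, it behaves like $x^{\beta_i}dx$ at $z_i$ and like $x^{-\alpha_a}dx$ at $p_a$.

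Consider closed 1-forms $\eta$ with values in this bundle, smooth on each face away from the vertices, and of size $O(|x|^{\epsilon-1})$ at the vertices for some $\epsilon>0$. Their periods along the sides define an element $[\eta]\in\mathcal Z_r$, and
\begin{equation}\label{bilinear}
\cA([\eta],[\eta'])=\frac\ii2\int\eta\wedge\bar\eta' .
\end{equation}
Indeed, each element of $\mathcal Z_r$ is represented by a form that is constant on each face, and for such forms \eqref{bilinear} is the formula for the signed area. A general $\eta$ differs from this representative by the differential of a continuous section vanishing at the vertices. By Stokes' formula, this differential does not contribute.

We use two families of such forms:
\begin{itemize}
\item the forms $f\omega$, where $f$ is meromorphic on $X$ with at most simple poles at the $z_i$;
\item the forms $\eta_q=\overline{q/\omega}$, where $q$ is a cotangent vector to $\cM_{g,m}$.
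\end{itemize}
They satisfy the growth condition because $0<\beta_i<1$ and $0<\alpha_a<1$. Let $\mathcal Z^+$ and $\mathcal Z^-$ be the spaces of their periods. By \eqref{bilinear}, these spaces are orthogonal, and
\begin{equation}\label{signs}
\cA([f\omega])=\int|f|^2d\mu_z,\qquad\cA([\eta_q])=-B_{\sigma_z}(q).
\end{equation}
Since $n>2g-2$, the Riemann--Roch theorem gives $\dim\mathcal Z^+=n-g+1$. Moreover $\dim\mathcal Z^-=D$. These dimensions add up to $d$, so
\[
\mathcal Z_r=\mathcal Z^+\oplus\mathcal Z^- .
\]

Let $\dot u\in\mathcal Z_r$ be represented by the piecewise constant form $a\,d\zeta+b\,d\bar\zeta$. The corresponding piecewise affine deformation has infinitesimal Beltrami coefficient $b$. The induced tangent vector to $\cM_{g,m}$ thus pairs with $q$ as
\[
\int b\,q=-\cA(\dot u,[\eta_q]).
\]
So the differential of the projection to $\cM_{g,m}$ has kernel $\mathcal Z^+$. By \eqref{signs}, it maps $(\mathcal Z^-,-\cA)$ isometrically onto the tangent space, equipped with the form dual to $B_{\sigma_z}$. The volume element of $\mathcal Z^-$ is therefore $\vol_{\sigma_z}$.

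\subsubsection{The directions at fixed conformal structure}

Fix $(X,p)$ and move the points $z_i$ with velocities $v_i$. The derivative $f_v$ of $\log\omega$ is a multivalued meromorphic function, with principal part $-\beta_iv_i/(x-z_i)$ at $z_i$. Its real part is single valued, and its periods give the derivative of $\rho$.

Identify $\mathrm{Hom}(\pi_1X,U(1))$ with the Jacobian of $X$. By Riemann's bilinear relations, as in Abel's theorem, the derivative of $\rho$ is, up to sign, the vector $\big(\sum_i\beta_i\xi_k(v_i)\big)_{k\le g}$. This map has rank $g$, because no non-zero holomorphic 1-form vanishes at $n>2g-2$ points. The Jacobian has volume $1$ in these coordinates. Hence $d\rho$ pulls back to $\Lambda^g/g!$ on $X^n$.

If $\Lambda(v)=0$, then $f_v$ is single valued. Since $\omega$ vanishes at the moving points, the derivative of $u$ is $[f_v\omega]$. Differentiating $|\omega|^2=\sigma_z$ gives $\mathrm{Re}\,f_v=\mathrm{Re}\,F_v+\text{const}$. The same holds for $\ii v$. Both $f_v$ and $F_v$ are complex linear in $v$ modulo constants, so $f_v=F_v+\text{const}$.

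The component of $[f_v\omega]$ in $u^\perp$ is obtained by subtracting from $f_v$ its mean under $\mu_z$. By \eqref{signs}, its squared norm is $\Omega(v)$. Thus $(\ker\Lambda,\Omega)$ is isometric to $(\mathcal Z^+\cap u^\perp,\cA)$, and we have shown that
\begin{equation}\label{step3}
d\rho\ d\vol_{\cA|u^\perp}=\Big(\frac{\Lambda^g}{g!}\wedge\frac{\Omega^{n-g}}{(n-g)!}\Big)\ d\vol_{\sigma_z}.
\end{equation}

\subsubsection{The prepotential and the total mass}

For fixed $x$, and away from $z_i=x$, we have
\[
\partial_z\varphi_z(x)\cdot v=F_v(x),\qquad
\tfrac\ii2\partial\bar\partial\varphi_z(x)=-\pi\sum_i\beta_i\,dA_0(z_i).
\]
The mixed second derivative of $|x-z_i|^{2\beta_i}$ is the integrable function $\beta_i^2|x-z_i|^{2\beta_i-2}$, with no singular part. We may therefore apply $\partial\bar\partial$ to $I(z)=\int e^{\varphi_z}w\,dA_0$ under the integral sign. This gives \eqref{prepot} on the set where the $z_i$ and the $p_a$ are distinct.

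The function $\log I$ is continuous on all of $X^n$. If we add to it a local potential of $\pi\sum_i\beta_i\,dA_0(z_i)$, we get the logarithm of an integral of exponentials of plurisubharmonic functions, which is plurisubharmonic. So the right side of \eqref{prepot} is a closed positive current on $X^n$, with continuous local potentials.

By Bedford and Taylor \cite{BT}, the exterior powers of such a current are well defined, put no mass on proper analytic subsets, and represent the powers of its cohomology class. The form $\Lambda$ is smooth and closed. We can thus compute the total mass with $\Omega$ replaced by $\pi\sum_i\beta_i\,dA_0(z_i)$:
\begin{align*}
\int_{X^n}\frac{\Lambda^g}{g!}\wedge\frac{\Omega^{n-g}}{(n-g)!}
&=\sum_{\substack{N\subset\{1,\dots,n\}\\|N|=g}}\ \prod_{i\notin N}\pi\beta_i\ \prod_{j\in N}\beta_j^2\ \int_{X^g}\big|\det(\xi_k(z_j))\big|^2\\
&=\pi^{n-g}\,g!\,e_g(\beta)\prod_i\beta_i .
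\end{align*}
The integral over $X^g$ equals $g!$ because the $\xi_k$ are orthonormal. Hence \eqref{P} is a probability measure. Inserting this mass in \eqref{step1} and \eqref{step3} gives \eqref{gauge} and \eqref{Cbeta}. \hfill$\square$

\subsection{Concentration of the curvature}\label{pfConc}

In this subsection and the next, $(X,p)$ is fixed, and constants may depend on it and on $K$. On $\Delta_n(K)$ we have
\begin{equation}\label{small}
\max_i\beta_i\le\sqrt{K/n},\qquad 0\le\chi^g-g!\,e_g(\beta)\le C/n .
\end{equation}
For $M>0$, let $G_M=\max(G,-M)$, which is continuous on $X\times X$. The map $\nu\mapsto\varphi_\nu$ is continuous from the weak topology to $L^1(dA_0)$, and $\varphi_\nu$ is uniformly bounded above. By dominated convergence, $I(\nu)$ is continuous in $\nu$.

\begin{proposition}\label{propConc}
Let $\mathcal O$ be a weak neighbourhood of $\nu_*$. There is $c>0$ such that, for all large $n$ and all $\beta\in\Delta_n(K)$,
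\[
P_{X,\beta}\big(\nu_z\notin\mathcal O\ \text{ or }\ \nu'_z\notin\mathcal O\big)\le e^{-cn}.
\]
\end{proposition}

\begin{proof}
\emph{A bound on the density.} Take $\sigma_0$-unit vectors at the $z_i$ as a basis. All the terms in the binomial expansion of $(\Lambda+\Omega)^n/n!$ are non-negative. By Hadamard's inequality,
\[
\frac{\Lambda^g}{g!}\wedge\frac{\Omega^{n-g}}{(n-g)!}
\ \le\ \det(\Lambda+\Omega)\prod_idA_0(z_i)
\ \le\ \prod_i(\Lambda_{ii}+\Omega_{ii})\,dA_0(z_i).
\]
We have $\Lambda_{ii}\le C\beta_i^2$. We bound the variance $\Omega_{ii}$ by the second moment, and use $|2\partial G|=|\nabla G|$. With \eqref{P} and \eqref{small}, this gives
\begin{equation}\label{Hadamard}
dP_{X,\beta}\le C\prod_{i=1}^n\Big(C\beta_i+\frac{\beta_i}\pi\int|\nabla_{z_i}G(x,z_i)|^2\,d\mu_z(x)\Big)\,dA_0(z_i).
\end{equation}

\emph{An approximate identity.} For $b>0$, put
\[
k_b(x,y)=\frac b\pi\,|\nabla_yG(x,y)|^2\,e^{2bG(x,y)} .
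\]
With $s=d_0(x,y)$, we have $|\nabla_yG|^2=s^{-2}(1+O(s))$ and $e^{2bG}=s^{2b}(1+O(b))$. For every fixed $s_0>0$,
\[
\frac b\pi\int_0^{s_0}s^{2b-2}\,2\pi s\,ds=s_0^{2b}\longrightarrow1\qquad(b\to0),
\]
while $k_b=O(b)$ for $s\ge s_0$. Hence, for every continuous function $f$,
\begin{equation}\label{approx}
\int k_b(x,y)f(y)\,dA_0(y)\longrightarrow f(x)\qquad\text{uniformly in $x$, as }b\to0 .
\end{equation}

\emph{A local estimate.} The pairs of probability measures on $X$ form a compact space. It is therefore enough to show that each pair $(\nu,\nu')\ne(\nu_*,\nu_*)$ has a neighbourhood $\mathcal U$ such that the event $(\nu_z,\nu'_z)\in\mathcal U$ has exponentially small probability.

Since \eqref{fixed} has the unique solution $\nu_*$, one of $\nu$ and $\nu'$ differs from $\mu_\nu$. Call it $\tilde\nu$. Let $\sum_ic_i\delta_{z_i}$ be the corresponding measure $\nu_z$ or $\nu'_z$. In both cases
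\[
\sum_ic_i=1,\qquad\sum_ic_i^2\le K'/n,\qquad K'=\max(1,K/\chi^2).
\]
Choose a continuous function $f$ with $|f|\le1$, and $\delta\in(0,1)$, such that
\[
\int f\,d\tilde\nu\ge\int f\,d\mu_\nu+3\delta .
\]
Put $\epsilon=\delta^2/(16K')$ and $\varphi^M=2\chi\int G_M(\cdot,y)\,d\nu(y)$. As $M\to\infty$, the functions $\varphi^M$ decrease to $\varphi_\nu$. Fix $M$ such that the measure
\[
\mu^M=I(\nu)^{-1}e^{\varphi^M}w\,dA_0\ \ge\ \mu_\nu
\]
has total mass at most $1+\epsilon$.

Now choose $\mathcal U$ so small that, for large $n$, the event $(\nu_z,\nu'_z)\in\mathcal U$ implies:
\begin{enumerate}
\item[(a)] $I(z)\ge e^{-\epsilon}I(\nu)$;
\item[(b)] $\varphi_z(x)\le\varphi^M(x)+\epsilon+2\beta_iG(x,z_i)$ for all $x$ and all $i$;
\item[(c)] $\sum_ic_if(z_i)\ge\int f\,d\mu_\nu+2\delta$.
\end{enumerate}
Condition (b) can be met because
\[
2\sum_{j\ne i}\beta_jG(x,z_j)\le2\chi\int G_M(x,y)\,d\nu_z(y)+2\beta_iM ,
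\]
where $G_M$ is uniformly continuous and $\max_i\beta_i\to0$.

By (a) and (b), on this event the $i$-th factor of \eqref{Hadamard} is at most $\gamma_{\beta_i}(dz_i)$, where
\[
\gamma_b(dy)=\Big(Cb+e^{2\epsilon}\int k_b(x,y)\,d\mu^M(x)\Big)\,dA_0(y).
\]
These measures do not depend on the other points. By \eqref{approx} and Fubini's theorem, $\gamma_b$ converges weakly to $e^{2\epsilon}\mu^M$ as $b\to0$. So for large $n$, every $\gamma_{\beta_i}$ has mass at most $e^{4\epsilon}$. After normalization, it gives $f$ a mean at most $\int f\,d\mu_\nu+3\epsilon$, which is less than $\int f\,d\mu_\nu+\delta$.

Under the product of the normalized measures $\gamma_{\beta_i}$, the points are independent, and (c) requires $\sum_ic_if(z_i)$ to exceed its mean by $\delta$. By Hoeffding's inequality, this has probability at most $\exp(-\delta^2n/2K')=e^{-8\epsilon n}$. Therefore
\[
P_{X,\beta}\big((\nu_z,\nu'_z)\in\mathcal U\big)\le Ce^{4\epsilon n}e^{-8\epsilon n}=Ce^{-4\epsilon n}.\qedhere
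\]
\end{proof}

\subsection{Convergence of the metric}

The next lemma is deterministic. It combines an exponential estimate in the manner of Brezis and Merle \cite{BM} with a case of Reshetnyak's convergence theorem \cite{Reshetnyak}. We give a direct proof.

\begin{lemma}\label{lemMetric}
Let $\nu_n\to\nu_*$ weakly. Then $\mu_{\nu_n}\to\nu_*$ in total variation, $B_{\sigma_{\nu_n}}\to B_{\sigma_*}$, and the distance of $\sigma_{\nu_n}$ converges uniformly to $d_*$.
\end{lemma}

\begin{proof}
Write $\sigma_{\nu_n}=e^{U_n}\sigma_*$. The density of $\nu_*$ is in $L^{t}$ for some $t>1$, so $\varphi_{\nu_*}$ is continuous. By Dini's theorem it is the uniform limit of $2\chi\int G_M\,d\nu_*$. Since also $I(\nu_n)\to I(\nu_*)$, we have
\begin{equation}\label{Un}
U_n=\epsilon_{n,M}-2\chi\int(G_M-G)(\cdot,y)\,d\nu_n(y),\qquad
\lim_{M\to\infty}\limsup_{n\to\infty}\|\epsilon_{n,M}\|_\infty=0 .
\end{equation}
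Moreover
\[
0\le G_M-G\le\log^+(r_M/d_0),\qquad r_M=Ce^{-M}.
\]
In particular $\limsup_n\sup U_n\le0$, and $U_n\to0$ in $L^1(dA_0)$.

\emph{Area and zero modes.} Fix $k\ge1$ and put $\eta=1/(2k\chi)$. Since $\nu_*$ has no atoms, we can choose $M$ so that every closed ball of radius $2r_M$ has $\nu_*$-mass less than $\eta$. Cover $X$ by finitely many balls $B(x_j,r_M)$. For large $n$, each $B(x_j,2r_M)$ has $\nu_n$-mass less than $\eta$. For $x\in B(x_j,r_M)$, Jensen's inequality gives
\[
\exp\Big(\frac1\eta\int\log^+\frac{r_M}{d_0(x,y)}\,d\nu_n(y)\Big)\le1+\frac1\eta\int\frac{r_M}{d_0(x,y)}\,d\nu_n(y).
\]
The right side has a bounded integral in $x$. By \eqref{Un}, $e^{-U_n}$ is bounded in $L^k$ for large $n$. As $k$ is arbitrary, $e^{\pm U_n}\to1$ in every $L^k(dA_0)$ with $k<\infty$.

Near $p_a$, the densities of $\sigma_*$ and of $|q|^2/\sigma_*$ are $O(|x|^{-2\alpha_a})$ and $O(|x|^{2\alpha_a-2})$. Both lie in $L^t$ for some $t>1$. The first two assertions follow from H\"older's inequality.

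\emph{Distances.} The upper bound follows from $\limsup_n\sup U_n\le0$. For the lower bound, take a path from $x$ to $x'$, and put $L=d_*(x,x')$. For $0\le s\le L$, let $x_s$ be the first point of the path with $d_*(x,x_s)=s$. Since $d_*(x,\cdot)$ is 1-Lipschitz for $\sigma_*$, the length of the path for $\sigma_{\nu_n}$ is at least
\[
\int_0^Le^{U_n(x_s)/2}ds\ \ge\ L+\frac12\int_0^LU_n(x_s)\,ds .
\]
We have $d_*\le Cd_0^{\,\kappa}$, where $\kappa=\min(1,1-\alpha_1,\dots,1-\alpha_m)>0$. Hence
\[
d_0(x_s,y)\ge c\,|s-d_*(x,y)|^{1/\kappa}\qquad\text{for all }y,
\]
and so $\int_0^L(G_M-G)(x_s,y)\,ds\le Cr_M^{\kappa}$. By \eqref{Un}, the length of the path is at least
\[
L-C\|\epsilon_{n,M}\|_\infty-Cr_M^\kappa ,
\]
uniformly in the path and in its endpoints. We conclude by letting $n\to\infty$, and then $M\to\infty$.
\end{proof}

\subsection{Proof of theorems \ref{thMain} and \ref{thZ}}\label{pfMain}

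\subsubsection{No mass escapes to the boundary}

For every conformal metric $\sigma$ of area $1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
B_\sigma(q)\ge\Big(\int_X|q|\Big)^2 .
\end{equation}
The right side is the squared Teichm\"uller norm of the cotangent vector $q$. McMullen \cite{McMullen} proved that the Teichm\"uller metric on $\cM_{g,m}$ is bi-Lipschitz equivalent to a K\"ahler metric of finite volume. By \eqref{CS}, all the volume elements $\vol_\sigma$ are thus bounded by a fixed multiple of the volume form of that metric.

Put
\[
W(X,z)=\frac{\det B_{\sigma_*}}{\det B_{\sigma_z}} .
\]
We have shown that $1$ and $W$ are both bounded by a function $\overline W(X)$, which is integrable for $\vol_{\sigma_*}$ and independent of $n$, $\beta$ and $z$. Equation \eqref{gauge} reads
\begin{equation}\label{final}
dR_\beta=C(\beta)\ W\ dP_{X,\beta}\ d\vol_{\sigma_*}.
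\end{equation}

\subsubsection{Fixed cone angles}

Take any sequence $\beta=\beta^{(n)}\in\Delta_n(K)$. For each fixed $(X,p)$, Proposition~\ref{propConc} and Lemma~\ref{lemMetric} show that $W\to1$ in $P_{X,\beta}$-probability. By dominated convergence,
\begin{equation}\label{TV}
\int_{\cM_{g,m}}\int_{X^n}|W-1|\ dP_{X,\beta}\ d\vol_{\sigma_*}\longrightarrow0 .
\end{equation}
The sequence being arbitrary, this convergence is uniform on $\Delta_n(K)$.

So $R_\beta/C(\beta)$ is asymptotically equal, in total variation, to $dP_{X,\beta}\,d\vol_{\sigma_*}$. As $P_{X,\beta}$ is a probability measure, the projection of the latter to $\cM_{g,m}$ is exactly $\vol_{\sigma_*}=(4\pi\chi)^{-D}d\WP$. This proves assertion (1) of Theorem~\ref{thMain} for $R_\beta$.

The convergence of the distance and of the three measures holds under $P_{X,\beta}$ for each $(X,p)$, by the same proposition and lemma. It passes to $R_\beta$ by dominated convergence and \eqref{TV}.

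Finally, $\nu_*$ has full support, so the vertices become dense for $d_*$, and hence for $d_n$. The circumdisc of a Delaunay triangle is an immersed disc with no vertex in its interior. Its radius is thus the distance from its centre to the set of vertices, which tends to $0$ uniformly. This proves (2) and (3) for $R_\beta$.

\subsubsection{Integration over the cone angles}

Put
\[
C_n=\frac{\pi^n(4\pi)^{g-1}\chi^g}{\prod_a2\sin(\theta_a/2)} .
\]
On $\Delta_n$ we have $g!\,e_g(\beta)\le\chi^g$, and
\[
1\le\prod_i\frac{\pi\beta_i}{\sin\pi\beta_i}\le\exp\Big(C\sum_i\beta_i^2\Big)\le e^{C\chi}.
\]
By \eqref{Cbeta} and \eqref{final}, the total mass of $R_\beta/C_n$ is bounded uniformly in $n$ and in $\beta\in\Delta_n$. In particular $R$ is finite. By \eqref{small}, $C(\beta)/C_n\to1$ uniformly on $\Delta_n(K)$.

The simplex $\{\beta_i>0,\ \sum_i\beta_i=\chi\}$ has volume $\chi^{n-1}/(n-1)!$. Under its uniform probability measure, $\sum_i\beta_i^2$ has mean $2\chi^2/(n+1)$. For $n>4K$, the inequality $\sum_i\beta_i^2\le K/n$ implies $\beta_i<\frac12$ for all $i$. By Markov's inequality, the complement of $\Delta_n(K)$ therefore occupies a fraction at most $2\chi^2/K$ of the simplex.

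We now integrate \eqref{final} over $\beta$, and let $n\to\infty$ and then $K\to\infty$. This gives
\[
Z_n\sim C_n\ \frac{\chi^{n-1}}{(n-1)!}\ (4\pi\chi)^{-(3g-3+m)}\,V_{g,m}(\theta),
\]
which is \eqref{Zn}. It also shows that under $R/Z_n$ the event $\beta\notin\Delta_n(K)$ has probability $O(1/K)$, uniformly for large $n$. Assertions (1)--(3) for $R$ then follow from the uniform statements for $R_\beta$. This completes the proof of Theorems~\ref{thMain} and~\ref{thZ}. \hfill$\square$

\section{Conclusion}

We have shown that a local measure on Euclidean Delaunay triangulations with negative curvature has topological gravity as its continuum limit, in every genus. The convergence holds for the metric, for the law of the moduli and for the partition function. The structures brought out by David and Eynard each have a part in the proof. The K\"ahler form makes the curvature constant. Its Chern number shows that the integral over the vertices does not depend on the moduli. The Faddeev--Popov determinant of the zero modes is then all that remains, and it becomes the Weil--Petersson volume form.

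The sign of the curvature is essential in our argument, since it makes $\Omega$ positive. The measure \eqref{RT} and Theorem~\ref{thArea} make sense for both signs. With curvatures of order one and of both signs, we expect a Liouville limit instead. The crossover should occur when $\sum_i\beta_i^2$ is of order one. Neither of these regimes is treated here.

\end{document}
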